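\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\swapnumbers
\theoremstyle{definition}
\newtheorem{ttt}{}[section]
\newtheorem{nota}[ttt]{Notation}
\newtheorem{defi}[ttt]{Definition}
\newtheorem{meto}[ttt]{Approach}
\newtheorem{rems}[ttt]{Remarks}
\newtheorem{remark}[ttt]{Remark}
\newtheorem{ex}[ttt]{Example}
\theoremstyle{plain}
\newtheorem{theo}[ttt]{Theorem}
\newtheorem{coro}[ttt]{Corollary}
\newtheorem{prop}[ttt]{Proposition}
\newtheorem{lem}[ttt]{Lemma}
\newtheorem{subl}[ttt]{Sublemma}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\calO}{\mathscr O}
\newcommand{\calT}{\mathscr T}
\newcommand{\calD}{\mathscr D}
\newcommand{\calP}{\mathscr P}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Fil}{Fil}
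\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\step}[2]{\smallskip\noindent{\em #1 step.} #2\par\smallskip\noindent}

\title{The Tate classes of a hypersurface\\ and its reduction modulo $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an even dimension $2m$ and a prime $p\geq m+2$. We prove that almost every smooth hypersurface of large degree over $\bbZ/p^2\bbZ$ has no lift, ramified or not, that carries a primitive Tate class. In particular, all its lifts to number fields satisfy the Tate conjecture for $p$-adic cohomology. This yields a Noether--Lefschetz theorem, in every even dimension, for hypersurfaces whose coefficients stay bounded while the degree grows.
\end{abstract}

\section{Introduction}

\begin{ttt}
Let $X\subset\Pb^{n+1}$ be a smooth hypersurface of degree $d$ and of even dimension $n=2m\geq2$. Write $h$ for the hyperplane class. By the Noether--Lefschetz theorem, if $d\geq4$ and $X$ is very general over $\bbC$, then every algebraic class in $H^n(X,\bbQ)$ is a multiple of~$h^m$.

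It is much harder to say which hypersurfaces over $\bbQ$ behave in this way. T.~Terasoma \cite{Te} proved that some do, using Hilbert's irreducibility theorem; see also \cite{An,BBU}. Explicit surfaces are due to T.~Shioda \cite{Sh} and R.~van~Luijk \cite{vL}. D.~Maulik and B.~Poonen \cite{MP} showed that, in the case of good reduction, the locus where the Picard rank jumps is nowhere $p$-adically dense. The general results treat one degree at a time. They do not bound, independently of $d$, the size of the coefficients or the $p$-adic precision that is needed.
\end{ttt}

\begin{meto}[Elsenhans--Jahnel \cite{EJ}, Costa--Sert\"oz \cite{CS}]\label{app}
For an individual hypersurface over $\bbQ$, one may try to work with one prime $p$ of good reduction.

i) Determine the Tate classes of the reduction from the action of Frobenius.

ii) Show that the primitive ones are obstructed modulo a power of $p$.

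\noindent
A.-S.~Elsenhans and J.~Jahnel did this for $K3$ surfaces. Since the cokernel of the specialization of Picard groups is torsion-free for $p\neq2$, an obstruction modulo $p^2$ was enough in their examples. E.~Costa and E.~Sert\"oz gave a crystalline algorithm for hypersurfaces of any even dimension. Step ii) cannot be omitted. For even $d$, the primitive cohomology has odd dimension, so the reduction always has a primitive Tate class.
\end{meto}

\begin{ttt}
We will show that, in large degree, this approach almost always succeeds. The prime may be fixed in advance and the obstruction modulo $p^2$ suffices. This is so although the rank of the cohomology grows like $d^{n+1}$.

For a ring $R$, write $S_d(R)$ for the forms of degree $d$ in $x_0,\ldots,x_{n+1}$ over $R$. Let $X$ be a smooth hypersurface over a finite extension $K$ of $\bbQ_p$. By a {\em Tate class} on $X$, we mean an element of $H^n_\et(X_{\overline K},\bbQ_p(m))$ fixed by an open subgroup of $\Gal(\overline K/K)$.
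\end{ttt}

\begin{defi}
A form $f\in S_d(\bbZ/p^2\bbZ)$ is {\em smooth} if it defines a smooth hypersurface modulo $p$. It is {\em general} if, in addition, the following holds. For every finite extension $K/\bbQ_p$ and every $F\in S_d(\calO_K)$ with $F\equiv f\pmod{p^2}$, all Tate classes on the hypersurface ``$F=0$'' are multiples of $h^m$.
\end{defi}

By Poonen's Bertini theorem \cite{Po}, the proportion of smooth forms tends, for $d\to\infty$, to
$$\delta_p:=(1-p^{-1})(1-p^{-2})\cdots(1-p^{-n-2})\,.$$

\begin{theo}\label{maini}
Let $n=2m\geq2$ and let $p\geq m+2$ be a prime number. Then, the forms that are smooth but not general make up a proportion $O(d^{-1/5})$ of $S_d(\bbZ/p^2\bbZ)$. The implied constant depends only on $m$.
\end{theo}

\begin{coro}\label{box}
Let the coefficients of $f\in S_d(\bbZ)$ be chosen independently and uniformly from a fixed set of $L$ consecutive integers. Let $\calP$ be the set of prime divisors $p$ of $L$ with $m+2\leq p<L$. Then, with probability at least
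$$1-\prod_{p\in\calP}(1-\delta_p)-o(1)\qquad(d\to\infty)\,,$$
the hypersurface $X$ given by $f=0$ is smooth and has the two properties below.

{\rm a)} Every algebraic class in $H^n(X(\bbC),\bbQ)$ is a multiple of $h^m$.

{\rm b)} For some $p\in\calP$, the Tate conjecture holds for the $p$-adic cohomology of $X$, in every codimension and over every number field.
\end{coro}

\begin{ex}
Choose the coefficients of a fourfold or a sixfold of large degree at random from the digits $0,\ldots,9$. Here, $\calP=\{5\}$ and $\delta_5>0.76$. Hence, a) and b) hold in more than $76\%$ of the cases. By a suitable choice of $L$, independent of $d$, the bound may be brought arbitrarily close to $1$ in any even dimension.
\end{ex}

\begin{rems}
a) We prove Theorem \ref{maini} and Corollary \ref{box} in Section \ref{final}. The model of bounded coefficients and growing degree is that of L.~Bary-Soroker and G.~Kozma \cite{BK}, who proved irreducibility of polynomials in one variable by reducing modulo prime divisors of $L$. For hypersurfaces, such a model is considered in \cite{BS}.

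b) We say nothing about forms with singular reduction. This is why the bound in Corollary \ref{box} stays below $1$ for fixed $L$. For $m\geq2$, we do not exclude Hodge classes that are not Tate classes. No attempt is made to find the degree from which the estimates become non-trivial.

c) The proof compares two numbers. For most reductions, the eigenspaces of Frobenius on the Tate classes modulo $p$ have dimension $O(d^{m+1/5}\log d)$ (Section \ref{mult}). On the other hand, the vanishing of the obstruction for one class imposes $\gg d^{m+1/4}$ linear conditions on the lift modulo $p^2$ (Section \ref{rank}). The eigenspaces may be defined over huge finite fields, so one cannot simply sum over their elements. Section \ref{param} provides a substitute.
\end{rems}

\section{The obstruction modulo $p^2$}

\begin{nota}
Throughout, $n=2m$ is fixed. Constants depend only on $m$, unless stated otherwise, and $d$ is large in terms of $m$. We put $k:=\overline\bbF_p$, $S:=k[x_0,\ldots,x_{n+1}]$, and
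$$D:=(m+1)d-n-2\,.$$
The Witt ring of $k$ is $W$ and its Frobenius is $\sigma$. For $f\in S_d$, let $J(f)$ be the ideal $(f,\partial_0f,\ldots,\partial_{n+1}f)$. For a linear form $\lambda\in S_a^\vee$ and $G\in S_b$, we define $G\lambda\in S_{a-b}^\vee$ by $A\mapsto\lambda(GA)$. For $\lambda\in S_D^\vee$, we write $\rk\lambda$ for the rank of the map
$$S_d\longrightarrow S_{D-d}^\vee\,,\qquad g\mapsto g\lambda\,.$$
\end{nota}

\begin{ttt}
In this section, $p\geq m+2$ and $f_0\in S_d(\bbF_p)$ is a smooth form. Let $X_0$ be the corresponding hypersurface over $k$ and $H:=H^n_{\rm cris}(X_0/W)$. As $X_0$ is defined over $\bbF_p$, the crystalline Frobenius is a product $\varphi=\Phi\tau$ of the linear Frobenius $\Phi$ and the $\sigma$-linear Galois action $\tau$. These commute.

The Hodge cohomology of a family of smooth hypersurfaces is locally free, and the Hodge--de Rham spectral sequence degenerates \cite[Th\'eor\`eme 1.5]{De1}. Thus, $H$ is free. Each lift $f\in S_d(\bbZ_p)$ of $f_0$ defines a Hodge filtration $\Fil_f^\bullet$ of $H$ by $\tau$-stable direct summands. Its image $\overline\Fil{}^\bullet$ in $\overline H:=H/pH$ is independent of $f$. We use two results of B.~Mazur \cite{Ma}, cf.\ \cite[\S8]{BO1}.

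i) For $i<p$, one has $\varphi(\Fil_f^i)\subseteq p^iH$.

ii) For every $i$, the image of $\{\xi\in H\mid\varphi\xi\in p^iH\}$ in $\overline H$ is $\overline\Fil{}^i$.

\noindent
By induction on $i$, they imply
$$\Lambda:=\{\xi\in H\mid\varphi\xi\in p^mH\}=\Fil_f^m+\,p\Fil_f^{m-1}+\cdots+p^mH\,.$$
For $\xi\in\Lambda$, let $\overline\xi$ be its image in $\overline\Fil{}^m/\overline\Fil{}^{m+1}=H^m(X_0,\Omega^m)$. Writing $\xi=\xi'+p\xi''$ with $\xi'\in\Fil_f^m$, we define the {\em obstruction}
$$o_f(\xi):=(\xi''\bmod p)\in\overline H/\overline\Fil{}^m\,.$$
The map $o_f$ is well defined, $W$-linear, and zero on $\Fil_f^m+\,p\Lambda$. Finally, put
\begin{align*}
T&:=\{\xi\in H\mid\varphi\xi=p^m\xi\ \text{ and }\ \tau^a\xi=\xi\text{ for some }a\geq1\}\,,\\
M_f&:=\bigl(T\cap(\Fil_f^m+\,p\Lambda)\bigr)/pT\,.
\end{align*}
Then, $T\subset\Lambda$ is a free $\bbZ_p$-module, $T\otimes W$ injects into $H$, and $T\cap pH=pT$. On $T$, the map $\tau$ is an automorphism of finite order, inverse to $p^{-m}\Phi$. The subspace $M_f\subseteq T/pT$ is $\tau$-stable and annihilated by $o_f$. We extend $\tau$, $o_f$, and $\xi\mapsto\overline\xi$ to {\em $k$-linear} maps on $T\otimes_{\bbZ_p}k$.

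Let $\varepsilon\in H^1(X_0,\calT_{X_0}(-d))$ be the class of the normal bundle sequence. We choose its sign such that $g\varepsilon$ is the Kodaira--Spencer class of the family $f_0+tg$.
\end{ttt}

\begin{lem}\label{vary}
Let $f\in S_d(\bbZ_p)$ be a lift of $f_0$.

{\rm a)} Let $K/\bbQ_p$ be finite and $F\in S_d(\calO_K)$ be congruent to $f$ modulo $p^2$. Then, the space of Tate classes on ``$F=0$'' is of dimension at most $\dim_{\bbF_p}M_f$.

{\rm b)} For $g\in S_d(\bbZ_p)$ and $\xi\in\Lambda$, one has $o_{f+pg}(\xi)=o_f(\xi)-g\varepsilon\cdot\overline\xi$. Here, the cup product $g\varepsilon\cdot\overline\xi$ lies in $H^{m+1}(X_0,\Omega^{m-1})\subseteq\overline H/\overline\Fil{}^m$.
\end{lem}

\begin{proof}
Let $\calO$ be the ring of integers of the compositum of $K$ and $W[\frac1p]$. For $g\in S_d(\calO_K)$, consider the family $f+tg$ over $\calO[[t]]$, with Gauss--Manin derivation $\nabla$. For $a\geq1$, the crystalline isomorphism from the de Rham cohomology of the fiber $t=p^a$ to $H\otimes_W\calO$ is given by Taylor's formula \cite{BO1,BO2},
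$$s(p^a)\ \mapsto\ \sum_{i\geq0}\frac{p^{ai}}{i!}(\nabla^is)(0)\,.$$
If $s$ is a section of $\Fil^m$, then $\nabla^is$ is a section of $\Fil^{m-i}$. On the graded pieces, $\nabla$ is the cup product with the Kodaira--Spencer class \cite[1.4.1.6 and 1.4.1.7]{Ka}.

a) Take $a=2$. For $i\geq1$, the number $p^{2i}/i!$ is divisible by $p^{i+1}$. Hence, the Hodge filtration of ``$F=0$'' satisfies $\Fil_F^m\subseteq(\Fil_f^m+\,p\Lambda)\otimes_W\calO$. By faithful flatness, the saturated sublattice $T\cap\Fil_F^m$ of $T$ lies in $\Fil_f^m+\,p\Lambda$. Its rank is therefore at most $\dim M_f$. By the crystalline comparison theorem \cite{Fa,Ts}, the space of Tate classes is isomorphic to $(T\cap\Fil_F^m)\otimes\bbQ_p$.

b) Take $a=1$ and $K=\bbQ_p$. Write $\xi=s(0)+p\xi''$ for a section $s$ of $\Fil^m$. As $p\neq2$, the number $p^i/i!$ is divisible by $p^2$ for $i\geq2$. Thus, $s(0)+p(\nabla s)(0)\in\Fil_{f+pg}^m+\,p^2H$. This shows that $o_{f+pg}(\xi)$ is the class of $\xi''-(\nabla s)(0)$.
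\end{proof}

\begin{lem}[cf.\ \cite{FL}]\label{inj}
The map $M_f\otimes_{\bbF_p}k\to H^m(X_0,\Omega^m)$, $v\mapsto\overline v$, is injective.
\end{lem}

\begin{proof}
Let $\xi_1,\ldots,\xi_r\in T$ represent a basis of $M_f$. For $a\in W^r$, put $\xi(a):=\sum a_i\xi_i$. Then, $\xi(a)\in\Fil_f^m+\,p\Lambda$ and $\varphi\xi(a)=p^m\xi(\sigma a)$. The conditions $\xi(a)\in pH$ and $\overline{\xi(a)}=0$ define subspaces $U_0\subseteq U_1$ of $k^r$.

If $\overline{\xi(a)}=0$, then $\xi(a)\in\Fil_f^{m+1}+\,p\Lambda$. As $m+1<p$, this gives $\varphi\xi(a)\in p^{m+1}H$, i.e., $\xi(\sigma a)\in pH$. Hence, $\sigma U_1\subseteq U_0\subseteq U_1$. For reasons of dimension, the three spaces are equal. Being $\sigma$-stable, $U_0$ is spanned by vectors in $\bbF_p^r$. These vanish since $T\cap pH=pT$.
\end{proof}

\begin{lem}\label{lambda}
There is a linear map $H^m(X_0,\Omega^m)\to S_D^\vee$, $\omega\mapsto\lambda_\omega$, such that

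{\rm i)} its kernel is of dimension at most $1$,

{\rm ii)} $\lambda_\omega$ is annihilated by $J(f_0)$,

{\rm iii)} the linear map $g\mapsto g\varepsilon\cdot\omega$ on $S_d$ is of rank at least $\rk\lambda_\omega$.
\end{lem}

\begin{proof}
Let $\lambda_\omega$ be the result of multiplying $\omega$ by $\varepsilon$, $m$ times. It is an element of $H^n(X_0,\calO(-md))$, which is $(S/(f_0))_D^\vee$ by Serre duality.

i) Up to sign, multiplication by $\varepsilon$ is the connecting homomorphism of
$$0\longrightarrow\Omega^{a-1}_{X_0}(-d)\longrightarrow\Omega^a_{\Pb}|_{X_0}\longrightarrow\Omega^a_{X_0}\longrightarrow0\,.$$
For $0\leq i<m$, its kernel on $H^{m+i}(X_0,\Omega^{m-i}(-id))$ is thus a quotient of the middle term of the exact sequence
$$H^{m+i}(\Pb,\Omega_\Pb^{m-i}(-id))\to H^{m+i}(X_0,\Omega_\Pb^{m-i}(-id)|_{X_0})\to H^{m+i+1}(\Pb,\Omega_\Pb^{m-i}(-(i+1)d))\,.$$
By Bott's formula, the right-hand term vanishes. The left-hand term vanishes for $i>0$ and is one-dimensional for $i=0$.

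ii) The section $\partial_jf_0$ of $\calO_{X_0}(d-1)$ comes from a section of $\calT_\Pb(-1)$. Hence, $\partial_jf_0\cdot\varepsilon=0$.

iii) If $g\varepsilon\cdot\omega=0$, then $g\lambda_\omega=0$.
\end{proof}

\begin{prop}\label{crit}
Let $R(f_0)$ be the maximal multiplicity of a root of the characteristic polynomial of $\Phi$. For $\alpha\in k$, let $E_\alpha$ be the kernel of $(\tau-\alpha)^2$ on $T\otimes k$.

{\rm a)} One has $\dim E_\alpha\ll R(f_0)\log d$.

{\rm b)} Let $f\in S_d(\bbZ_p)$ lift $f_0$ and $g\in S_d(\bbZ_p)$. If $(f+pg\bmod p^2)$ is not general, then there are $\alpha\in k$ and $v\in E_\alpha$ such that
$$\lambda_{\overline v}\neq0\qquad\text{and}\qquad g\varepsilon\cdot\overline v=o_f(v)\,.$$
\end{prop}

\begin{proof}
a) We may assume $\alpha\neq0$. Filter $T$ by saturated $\tau$-stable sublattices such that the quotients $T_\nu$ are annihilated by distinct cyclotomic polynomials $C_\nu(\tau)$. The ring $\bbZ_p[t]/(C_\nu)$ is a product of discrete valuation rings. Over each of them, $T_\nu$ is free of rank at most $R(f_0)$. Hence, the cokernel of $\tau-\alpha$ on $T_\nu\otimes k$ is of dimension at most $R(f_0)$. It vanishes unless $\nu$ is $p^i$ times the order of $\alpha$. In that case, $T_\nu\neq0$ forces $2^i\leq\rk T\leq d^{n+1}$. Summing over $i$, we find $\dim\ker(\tau-\alpha)\ll R(f_0)\log d$. The dimension of $E_\alpha$ is at most twice as large.

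b) By Lemma \ref{vary}.a), $M_{f+pg}\otimes k$ is of dimension at least $2$. It contains a $\tau$-stable plane, and this plane is spanned by two vectors each lying in some $E_\alpha$. By Lemmas \ref{inj} and \ref{lambda}.i), one of them, $v$, satisfies $\lambda_{\overline v}\neq0$. As $o_{f+pg}(v)=0$, Lemma \ref{vary}.b) yields the equation.
\end{proof}

\section{Linear equations with parameters}\label{param}

\begin{ttt}\label{bezout}
We use B\'ezout's inequality in the following form \cite[Proposition 2.3]{HS}. Let $V$ be an irreducible variety of dimension $t$. Let $Z\subseteq V$ be cut out by any number of equations of degree at most $\delta$, where $\delta\geq1$. Then, the degrees of the irreducible components of $Z$ add up to at most $\delta^t\deg V$.
\end{ttt}

\begin{lem}\label{count}
Consider a system of $\Delta\geq1$ linear equations
\begin{equation}\label{system}
P(v)g+Q(v)y=c(v)
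\end{equation}
in $g$ and $y$, the entries of $P$, $Q$, and $c$ being polynomials of degree at most $1$ in $v\in k^a$. Let $s\geq1$ and call $v$ {\em admissible} if $\rk(P(v)\,|\,Q(v))-\rk Q(v)\geq s$.

Let $g$ be a random vector over $\bbF_p$ with independent coordinates, none of which takes any value with probability greater than $\theta\leq1$. Then, the probability that \eqref{system} holds for some admissible $v\in k^a$ and some vector $y$ over $k$ is at most $(2p\Delta)^a\theta^s$.
\end{lem}

\begin{proof}
Let $V\subseteq k^a$ be closed and irreducible of dimension $t$. We show by induction on $t$ that the probability is at most $(2p\Delta)^t\theta^s\deg V$ when $v$ is restricted to $V$.

\step{First}{A non-zero minor.}
Over the function field of $V$, choose columns of $Q$ forming a basis of its column space. Extend them by columns of $P$, indexed by a set $I$, to a basis of the column space of $(P\,|\,Q)$. Let $\pi$ be a maximal minor of the chosen columns that does not vanish identically on $V$. Then, $\deg\pi\leq\Delta$. At each $v\in V$ with $\pi(v)\neq0$, the chosen columns are still bases of the two column spaces. In particular, such a $v$ is admissible only if $\#I\geq s$.

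\step{Second}{The points with $\pi(v)\neq0$.}
Suppose $\#I\geq s$ and fix the coordinates $g_j$ for $j\notin I$. In \eqref{system}, we may assume $y$ to be supported on the chosen columns of $Q$. Cramer's rule gives $g_i=\ell_i(v)/\pi(v)$ for $i\in I$, with polynomials $\ell_i$ of degree at most $\Delta$. As $g_i\in\bbF_p$, the point $v$ lies on
$$Z:=\{v\in V\mid\ell_i(v)^p=\ell_i(v)\pi(v)^{p-1}\text{ for all }i\in I\}\,.$$
By \ref{bezout}, $Z$ has at most $(p\Delta)^t\deg V$ irreducible components. On each component not contained in ``$\pi=0$'', the functions $\ell_i/\pi$ take only finitely many values and are therefore constant. Thus, there are at most $(p\Delta)^t\deg V$ possibilities for $(g_i)_{i\in I}$. Each has probability at most $\theta^s$. This settles the case $t=0$.

\step{Third}{The points with $\pi(v)=0$.}
The components of this locus have dimension $t-1$ and total degree at most $\Delta\deg V$. The induction hypothesis applies to them, and $(p\Delta)^t+\Delta(2p\Delta)^{t-1}\leq(2p\Delta)^t$ for $t\geq1$.
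\end{proof}

\section{The rank of the obstruction}\label{rank}

\begin{remark}
Lower bounds for $\rk\lambda$ are the basis of the estimates of M.~Green \cite{Gr} and A.~Otwinowska \cite{Ot} for the codimension of Noether--Lefschetz loci. As in \cite{Ot}, we look for forms of low degree annihilating $\lambda$. The class of a linear subspace has rank of order $d^m$, which is too small for our purposes. We will show that a random reduction admits no $\lambda$ of rank nearly as small as that.
\end{remark}

\begin{lem}\label{support}
There is a constant $c_1>0$ with the following property. Let $f\in S_d$ be smooth, $e:=\lfloor d^{1/4}\rfloor$, and let $\lambda\in S_D^\vee$ be annihilated by $J(f)$. If $\rk\lambda\leq c_1ed^m$, then $\lambda$ is annihilated by a regular sequence $G_1,\ldots,G_{m+1}$ of forms of degree $e$.
\end{lem}

\begin{proof}
For $\mu\in S_a^\vee$, let $I(\mu)\subseteq S$ be its annihilator and $r_\mu(u):=\dim(S/I(\mu))_u$. This is the rank of the pairing $S_u\times S_{a-u}\to k$ defined by $\mu$. Thus, $r_\mu(u)=r_\mu(a-u)$ and $\rk\lambda=r_\lambda(d)$. Put
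$$t:=\lfloor d/(m+3)\rfloor\qquad\text{and}\qquad\kappa:=(t/2)^m/(m+1)!\,.$$
We may assume $e<t/2$.

\step{First}{One has $r_\lambda(t)\leq e\kappa$.}
For any homogeneous ideal $I$, the quotient $\dim(S/I)_u/\dim S_u$ is non-increasing in $u$. Indeed, one may replace $I$ by its initial ideal. Choose a monomial $x^b$ of degree $u+1$ uniformly and divide it by $x_i$ with probability $b_i/(u+1)$. The result is uniformly distributed, and it lies outside $I$ whenever $x^b$ does.

As $d\leq D-t\leq(m+1)d$, we obtain $r_\lambda(t)=r_\lambda(D-t)\leq(m+1)^{n+1}\rk\lambda$. For $c_1$ small enough, this is at most $e\kappa$.

\step{Second}{A variety of dimension $m$.}
Let $G$ be a form of degree $a\leq e$ such that $\mu:=G\lambda\neq0$. Put $u:=t-a$. We claim that the zero locus of $I(\mu)_u$ in $\Pb^{2m+1}$ has dimension at least $m$.

Otherwise, $I(\mu)_u$ contains a regular sequence of length $m+2$. Since $J(f)_d$ has no base point, it may be extended by $m$ elements of $J(f)_d$. The resulting complete intersection is Artinian of socle degree $(m+2)u+md-n-2<D-a$. As it annihilates $\mu\in S_{D-a}^\vee$, we get $\mu=0$, a contradiction.

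Hence, $I(\mu)_u$ vanishes on an irreducible variety $\Gamma$ of dimension $m$. Let $\delta$ be its degree and $r_\Gamma$ its Hilbert function. A general projection maps $\Gamma$ onto a hypersurface of degree $\delta$ in $\Pb^{m+1}$. Therefore,
\begin{equation}\label{hilb}
r_\mu(u)\ \geq\ r_\Gamma(u)\ \geq\sum_{0\leq i<\min(\delta,u+1)}\binom{u-i+m}{m}\ \geq\ \min(\delta,u+1)\,\kappa\,.
\end{equation}
The last inequality holds since the terms decrease with $i$ and their mean over $0\leq i\leq u$ is at least $u^m/(m+1)!$.

\step{Third}{An annihilating form in $m+2$ prescribed variables.}
Fix a set $\Sigma$ of $m+2$ of the variables. Suppose that $G\neq0$ is a form in these variables, of degree $a\leq e$, such that
\begin{equation}\label{inv}
r_{G\lambda}(t-a)\leq(e-a)\kappa\,.
\end{equation}
By the first step, $G=1$ is such a form. If $\mu=G\lambda\neq0$, take $\Gamma$ as above. As $u>e$, inequalities \eqref{hilb} and \eqref{inv} show $\delta\leq e-a$. The projection of $\Gamma$ to the $\Pb^{m+1}$ with coordinates $\Sigma$ has dimension at most $m$ and degree at most $\delta$. Thus, some form $G'\neq0$ of degree $\delta$ in the variables $\Sigma$ vanishes on $\Gamma$. Since $I(G'\mu)=(I(\mu):G')$, we have
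$$r_\mu(u)-r_{G'\mu}(u-\delta)=\dim\bigl(S/(I(\mu),G')\bigr)_u\geq r_\Gamma(u)\geq\delta\kappa\,.$$
This means that $GG'$ satisfies \eqref{inv}, too. The degree has increased, so the process ends with a form that annihilates $\lambda$.

\step{Fourth}{Conclusion.}
For every $\Sigma$, the space $I(\lambda)_e$ contains a non-zero form in the variables $\Sigma$. On the affine cone over its zero locus, any $m+2$ coordinates are thus algebraically dependent. The zero locus has dimension at most $m$, i.e., codimension at least $m+1$.
\end{proof}

\begin{lem}\label{oper}
Let $f\in S_d$ be smooth and $e=\lfloor d^{1/4}\rfloor$. Suppose that some $\lambda\neq0$ in $S_D^\vee$ is annihilated by $J(f)$ and by a regular sequence $G_1,\ldots,G_{m+1}\in S_e$. Put $B:=S/(G_1,\ldots,G_{m+1})$ and $e':=(m+1)e$.

Then, there is an operator $\vartheta=w+\sum_jw_j\partial_j$, with $w\in S_{e'}$ and $w_j\in S_{e'+1}$, such that the induced map $\vartheta\colon S_d\to B_{d+e'}$ sends $f$ to zero and is of rank at least $d^m/(2\,m!)$.
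\end{lem}

\begin{proof}
The ring $B$ is Cohen--Macaulay of dimension $m+1$.

\step{First}{The construction.}
Let $\calD$ be the vector space spanned by the operators $1$ and $x_i\partial_j$. Then, $\calD f=J(f)_d$ has no base point. Choose a point $y$ on each irreducible component of $\Proj B$. The linear forms $F\mapsto(\vartheta'F)(y)$ on $S_d$, for $\vartheta'\in\calD$, span the dual of the space of $1$-jets at $y$. This has dimension $n+2$. Hence, general elements $\vartheta_0,\ldots,\vartheta_{m+1}\in\calD$ have the following properties.

i) The forms $\vartheta_1f,\ldots,\vartheta_{m+1}f$ are a regular sequence on $B$.

ii) For each $y$, the $m+2$ linear forms $F\mapsto(\vartheta_iF)(y)$ on $S_d$ are independent.

\noindent
The ring $A:=B/(\vartheta_1f,\ldots,\vartheta_{m+1}f)$ is Artinian Gorenstein of socle degree $D+e'$. Under the duality $A_D^\vee\cong A_{e'}=B_{e'}$, the form $\lambda$ corresponds to some $a_0\neq0$. As $\vartheta_0f$ annihilates $\lambda$, we have $a_0\vartheta_0f=0$ in $A$. Consequently, there are $a_1,\ldots,a_{m+1}\in B_{e'}$ such that $\vartheta:=\sum_{i=0}^{m+1}a_i\vartheta_i$ satisfies $\vartheta f=0$ in $B$. Lifting the $a_i$ to $S$, we obtain an operator of the required shape.

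\step{Second}{The map $\vartheta\colon S_d\to B_{d+e'}$ is not zero.}
By ii), for general $F_0,\ldots,F_{m+1}\in S_d$, the determinant $\det(\vartheta_iF_j)$ vanishes at none of the points $y$. It is then not a zero divisor in $B$. If all $\vartheta F_j$ were zero, this determinant would annihilate $a_0$.

\step{Third}{The rank.}
For homogeneous $b\neq0$ in $B$, the annihilator of $b$ is contained in a minimal prime. Hence, $\dim bB_u\geq\binom{u+m}m$ for all $u\geq0$. For $F\in S_{d-1}$, the Leibniz rule gives
$$x_j\vartheta(x_iF)-x_i\vartheta(x_jF)=(x_jw_i-x_iw_j)F\,.$$
If some $x_jw_i-x_iw_j$ is non-zero in $B$, it follows that twice the rank is at least $\binom{d-1+m}m\geq d^m/m!$. Otherwise, Euler's formula shows $x_i\vartheta F=(x_iw+dw_i)F$ in $B$ for all $F\in S_d$. Since $B$ has positive depth, the second step implies that some $x_iw+dw_i$ is non-zero in $B$. The rank is then at least $\binom{d+m}m$.
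\end{proof}

\begin{prop}\label{high}
There is a constant $c_2>0$ such that the following holds for every prime $p$ and all smooth $f_0\in S_d(\bbF_p)$ outside a subset of $S_d(\bbF_p)$ of proportion $O(1/d)$. Every $\lambda\neq0$ in $S_D^\vee$ that is annihilated by $J(f_0)$ satisfies
$$\rk\lambda\geq c_2\,d^{m+1/4}\,.$$
\end{prop}

\begin{proof}
Take $c_2:=c_1/2$. If the assertion fails for $f_0$, then Lemmas \ref{support} and \ref{oper} provide a solution of
$$\vartheta f_0+G_1y_1+\cdots+G_{m+1}y_{m+1}=0\,,\qquad y_i\in S_{d+e'-e}\,.$$
This is a system of the type \eqref{system} for $g=f_0$, with $\Delta=O(d^{n+1})$. The parameter $v$ consists of the coefficients of $\vartheta$ and the $G_i$. Their number is $a=O(e^{n+1})=O(d^{(2m+1)/4})$. By Lemma \ref{oper}, $v$ is admissible for $s=d^m/(2\,m!)$. Lemma \ref{count}, with $\theta=1/p$, bounds the proportion by $p^{\,O(a\log d)-s}$. Since $(2m+1)/4<m$, this is at most $2^{-s/2}$ for large $d$.
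\end{proof}

\section{The multiplicities of the Frobenius eigenvalues}\label{mult}

\begin{remark}
We bound multiplicities by point counts and the Fej\'er kernel, as in A.~Brumer's work \cite{Br} on ranks of elliptic curves. Treating the points of a random hypersurface as independent events goes back to \cite{Po,BDFL}. Here, we need points of degree up to a constant times $d^{m+1}$. These may fail to impose independent conditions on forms of degree $d$.

We control the exceptions by the linear Kneser theorem of X.-D.~Hou, K.~H.~Leung, and Q.~Xiang \cite{HLX}. It states that non-zero $\bbF_p$-subspaces $A$ and $A'$ of a finite field satisfy $\dim AA'\geq\dim A+\dim A'-\dim E$. Here, $AA'$ is the span of all products and $E$ is the subfield $\{z\mid zAA'\subseteq AA'\}$, the {\em stabilizer} of $AA'$.
\end{remark}

\begin{subl}\label{kneser}
Let $x$ be a closed point of degree $j$ of $\Pb^{n+1}_{\bbF_p}$ and $r_x$ its Hilbert function. Then, $r_x$ is non-decreasing and, for all $u,e\geq1$,
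$$r_x(ue)\geq\min\bigl(j,\ u\,r_x(e)/2\bigr)\,.$$
\end{subl}

\begin{proof}
Normalize one coordinate of $x$ to $1$ and let $V\subseteq\bbF_{p^j}$ be the span of the coordinates. Then, $1\in V$ and $r_x(t)=\dim V^t$. Put $A:=V^e$ and suppose $A^u\neq\bbF_{p^j}$. The stabilizer $E$ of $A^u=(AE)^u$ is then a proper subfield. It is also the stabilizer of $(AE)^i$ for $1\leq i\leq u$. Since $A$ generates the field $\bbF_{p^j}$, the $E$-vector space $AE$ is strictly larger than $E$. Thus, $\dim AE\geq2\dim E$. Repeated application of the linear Kneser theorem yields $\dim A^u\geq u\dim AE-(u-1)\dim E\geq\frac u2\dim A$.
\end{proof}

\begin{lem}\label{points}
There is a constant $c_3>0$ with the following property. Let $f\in S_d(\bbF_p)$ be uniformly distributed and $X_f$ its zero locus. Then, for $1\leq j\leq c_3d^{m+1}$,
$$\bbE\,\bigl|\#X_f(\bbF_{p^j})-\#\Pb^n(\bbF_{p^j})\bigr|\ll\sqrt j\;p^{mj}\,.$$
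\end{lem}

\begin{proof}
Put $d':=\lfloor d/3\rfloor$. Call a closed point $x$ of degree $j$ {\em special} if $r_x(d')<j$. For any $x$, the probability of $f(x)=0$ is $p^{-r_x(d)}\geq p^{-j}$.

\step{First}{The special points.}
Write $\beta(e):=\binom{e+m+1}{m+1}$ for the number of monomials of degree $e$ in $m+2$ variables. Let $e=e(x)\geq1$ be minimal such that $r_x(e)<\beta(e)$. Then,
$$j\geq r_x(e)\geq\beta(e-1)\geq\max\Bigl(\frac{\beta(e)}{m+2},\ \frac{e^{m+1}}{(m+1)!}\Bigr)\,.$$
Let $M:=\binom{n+2}{m+2}$ and $u:=(2m+4)(M+1)$. We choose $c_3$ so small that the inequality above forces $ue\leq d'$. For special $x$, Sublemma \ref{kneser} then shows
$$r_x(d)\geq r_x(ue)\geq(M+1)\beta(e)\,.$$

On the other hand, by the definition of $e$, for each of the $M$ sets of $m+2$ variables, some non-zero form of degree $e$ over $\bbF_p$ in these variables vanishes at $x$. There are at most $p^{M\beta(e)}$ such $M$-tuples of forms. Each of them defines a set of dimension at most $m$, whose components have total degree at most $e^{n+1}$ by \ref{bezout}. This set has at most $e^{n+1}\#\Pb^m(\bbF_{p^j})\leq2e^{n+1}p^{mj}$ points over $\bbF_{p^j}$. Consequently,
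\begin{equation}\label{special}
\sum_{x\text{ special},\ \deg x=j}j\,p^{-r_x(d)}\ \leq\ 2p^{mj}\sum_{e\geq1}e^{n+1}p^{-\beta(e)}\ \ll\ p^{mj}\,.
\end{equation}

\step{Second}{The other points.}
Let $x\neq y$ be non-special of degree $j$. The ideal of $x$ is $(d'+1)$-regular. Hence, some form $G$ of degree $d'+1$ over $\bbF_p$ vanishes at $x$ but not at $y$. As $d-d'-1\geq d'$, the multiples of $G$ of degree $d$ take every value at $y$. It follows that the evaluation map $S_d(\bbF_p)\to\bbF_{p^j}\times\bbF_{p^j}$ at $x$ and $y$ is surjective.

For non-special $x$, the events $f(x)=0$ are therefore pairwise independent, each of probability $p^{-j}$. Let $P_j\leq2p^{(n+1)j}$ be the number of geometric points of $\Pb^{n+1}$ of exact degree $j$. The number of non-special ones that lie on $X_f$ has variance at most $jP_jp^{-j}\leq2jp^{nj}$.

\step{Third}{Conclusion.}
Let $N_j$ be the number of all geometric points of exact degree $j$ on $X_f$. By \eqref{special}, the special points contribute $O(p^{mj})$ both to $\bbE N_j$ and to $P_jp^{-j}$. With the second step, this gives
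$$\bbE\,|N_j-P_jp^{-j}|\ll\sqrt j\;p^{mj}\,.$$
Further, $P_j=\#\Pb^{n+1}(\bbF_{p^j})+O(p^{(n+1)j/2})$ implies $P_jp^{-j}=\#\Pb^n(\bbF_{p^j})+O(p^{mj})$. The same estimates show $\bbE N_i\ll p^{ni}$ for $i\leq j$. Thus, the points whose degree is a proper divisor of $j$ contribute $\ll\sum_{i\leq j/2}p^{ni}\ll p^{mj}$.
\end{proof}

\begin{prop}\label{average}
Put $R(f_0):=0$ if $f_0$ is not smooth. Then, for every prime $p$, the mean of $R(f_0)$ over $S_d(\bbF_p)$ is $O(d^m)$.
\end{prop}

\begin{proof}
Let $f_0$ be smooth. Write the eigenvalues of $p^{-m}\Phi$ as $1,\gamma_1,\ldots,\gamma_b$, where $b<d^{n+1}$. By \cite{De2,KM}, we may view them as complex numbers of absolute value $1$, and
$$t_j:=\gamma_1^j+\cdots+\gamma_b^j=p^{-mj}\bigl(\#X_{f_0}(\bbF_{p^j})-\#\Pb^n(\bbF_{p^j})\bigr)\,.$$
Let $N:=\lfloor c_3d^{m+1}\rfloor$. If $\gamma$ occurs $r$ times among the $\gamma_i$, then
$$rN^2\leq\sum_{i=1}^b\,\Bigl|\sum_{j=0}^{N-1}(\gamma_i/\gamma)^j\Bigr|^2\leq N\Bigl(b+2\sum_{j=1}^{N-1}|t_j|\Bigr)\,.$$
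The right-hand side does not depend on $\gamma$. By Lemma \ref{points}, the mean of $R(f_0)$ is
$$\ll1+b/N+\sqrt N\ll d^m+d^{(m+1)/2}\ll d^m\,.\qedhere$$
\end{proof}

\section{The proportion of general forms}\label{final}

\begin{theo}\label{main}
Let $p\geq m+2$. There is a subset of $S_d(\bbF_p)$ of proportion $O(d^{-1/5})$ such that every smooth $f_0$ outside it has the following property.

Let $f\in S_d(\bbZ_p)$ lift $f_0$. Let $g\in S_d(\bbF_p)$ have independent random coefficients, none of which takes any value with probability greater than $\theta\leq1$. Then, the probability that $f+pg\in S_d(\bbZ/p^2\bbZ)$ is not general is at most
$$p^{\,O(d^{m+1/5}\log^2d)}\;\theta^{\,c_2d^{m+1/4}}\,.$$
In particular, Theorem \ref{maini} holds.
\end{theo}

\begin{proof}
Exclude the exceptions of Proposition \ref{high} and the forms with $R(f_0)>d^{m+1/5}$. By Proposition \ref{average} and Markov's inequality, their proportion is $O(d^{-1/5})$.

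For any other smooth $f_0$, Proposition \ref{crit}.a) gives $\dim E_\alpha\ll d^{m+1/5}\log d$. At most $d^{n+1}$ of the spaces $E_\alpha$ are non-zero, and they do not depend on $g$. If $f+pg$ is not general then, by Proposition \ref{crit}.b),
$$g\varepsilon\cdot\overline v=o_f(v)$$
for some $\alpha$ and some $v\in E_\alpha$ with $\lambda_{\overline v}\neq0$. For fixed $\alpha$, this is a system of at most $d^{n+1}$ linear equations in $g$, depending linearly on $v$. By Lemma \ref{lambda} and Proposition \ref{high}, its rank is at least $s:=c_2d^{m+1/4}$ whenever $\lambda_{\overline v}\neq0$. We apply Lemma \ref{count}, with $Q=0$ and $a=\dim E_\alpha$, and sum over $\alpha$. This yields the bound stated.

For Theorem \ref{maini}, let $g$ be uniformly distributed. Then, $\theta=1/p$ and, for $d$ large in terms of $m$, the bound is at most $2^{-s/2}$.
\end{proof}

\begin{ttt}
{\bf Proof of Corollary \ref{box}.}
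Let $p\in\calP$. As $p$ divides $L$, the reduction $f_0$ of $f$ is uniformly distributed. Conditionally on $f_0$, we have $f=f_1+pg$ for a fixed lift $f_1$. The coefficients of $g$ are independent and uniformly distributed on $L/p\geq2$ consecutive integers. As $p\geq3$, none of them takes any value modulo $p$ with probability greater than $1/2$. By Theorem \ref{main}, with $p$ fixed, the probability that $(f\bmod p^2)$ is smooth but not general tends to zero.

The reductions modulo the various $p\in\calP$ are independent. By \cite{Po}, at least one of them is smooth with probability $1-\prod_{p\in\calP}(1-\delta_p)+o(1)$. Hence, up to $o(1)$, this is also the probability that $(f\bmod p^2)$ is general for some $p\in\calP$.

Suppose this is the case. Then, $X$ is smooth. A class in $H^n_\et(X_{\overline\bbQ},\bbQ_p(m))$ fixed by an open subgroup of $\Gal(\overline\bbQ/\bbQ)$ is a Tate class on $X_{\bbQ_p}$ and, therefore, a multiple of $h^m$. In the other even degrees, the cohomology is spanned by powers of $h$. This proves b). Every cycle on $X_\bbC$ is algebraically equivalent to one defined over a number field. Thus, a) follows from the comparison of singular and \'etale cohomology. \qed
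\end{ttt}

\end{document}
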